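\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\kk}{\mathbf k}
\newcommand{\btwo}{\beta_1^{(2)}}
\newcommand{\limo}{\lim\nolimits_\omega}
\newcommand{\one}{\mathbf 1}

\title{Finitely presented groups with positive first $\ell^2$-Betti number\\ are acylindrically hyperbolic.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a finitely presented group whose first $\ell^2$-Betti number is positive admits a non-elementary convergence action, and is therefore acylindrically hyperbolic.
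A problem raised by D.~Osin is thereby settled.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{}
Let $G$ be an infinite finitely generated group and $\Gamma$ one of its Cayley graphs.
A real valued function on $G$ has \emph{finite energy} if its increments along the edges of $\Gamma$ are square summable.
The first $\ell^2$-Betti number $\btwo(G)$ is the von Neumann dimension of the space of harmonic functions of finite energy, taken modulo constants \cite{CG86,BV97} (see Section~\ref{sec: betti}).
It has been computed or estimated for many groups \cite{Luc02}. For example it is
\begin{enumerate}
	\item zero for amenable groups, Kazhdan groups and direct products of two infinite groups,
	\item positive for non-abelian free groups, closed surface groups of genus at least two, and more generally groups of deficiency at least two.
\end{enumerate}
The groups in the second list all display the following form of negative curvature.

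\begin{defi}{\rm \cite{Osi16}}
An isometric action of a group $G$ on a metric space is \emph{acylindrical} if for every $\epsilon>0$ there are $R,N>0$ with the following property: given two points at distance at least $R$, at most $N$ elements of $G$ move both of them by at most $\epsilon$.
The group $G$ is \emph{acylindrically hyperbolic} if it is not virtually cyclic and acts acylindrically, with unbounded orbits, on a Gromov hyperbolic geodesic space.
\end{defi}

Some consequences of negative curvature hold for all finitely generated groups with $\btwo>0$.
For instance D.~Osin, K.~Toyosawa and Z.~Yang recently proved that they are properly proximal \cite{OTY26}.
Acylindrical hyperbolicity itself can fail, since there are finitely generated torsion groups \cite{Osi09} and finitely generated simple groups \cite{OT13} with $\btwo>0$.
These examples are built by imposing infinitely many relations.
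For finitely presented groups the following is known.

\begin{theo}[Osin]{\rm \cite{Osi15}}
\label{res: osin}
Let $G$ be a finitely presented group with $\btwo(G)>0$.
If $G$ maps onto $\Z$, then $G$ is acylindrically hyperbolic.
\end{theo}

Suppose that only a finite index subgroup of $G$ maps onto $\Z$.
By W.~L\"uck's approximation theorem, this is the case whenever $G$ is residually finite.
Theorem~\ref{res: osin} then applies to that subgroup (see \cite{MO19} about the passage from the subgroup to $G$).
The map onto $\Z$ serves to split the group as an HNN extension, so the method gives no information on groups without finite quotients.
Osin asked whether finite presentability alone is enough \cite{Osi15,Osi18}.
As far as we know, it was not even known whether a finitely presented group with $\btwo>0$ can be simple, or whether it must contain a non-abelian free subgroup.
J.~Peterson and A.~Thom obtained free subgroups for torsion-free groups satisfying a weak form of the Atiyah conjecture \cite{PT11}.
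We answer Osin's question in full.

\begin{theo}
\label{res: intro - main}
Every finitely presented group $G$ with $\btwo(G)>0$ is acylindrically hyperbolic.
\end{theo}

Thus such a group contains free subgroups and is SQ-universal (see Corollary~\ref{res: consequences}).

\paragraph{}
Our result is in fact stronger in two respects.
First, we construct a non-elementary convergence action of $G$, which implies acylindrical hyperbolicity by a theorem of B.~Sun \cite{Sun19}.
Second, a relative or homological finiteness assumption suffices.
We say that $G$ is \emph{finitely presented relative to} subgroups $H_1,\dots,H_m$ if it is obtained by adding finitely many relations to the free product of the $H_i$ and a free group of finite rank \cite{Osi06}.

\begin{theo}
\label{res: intro - relative}
Let $G$ be a finitely generated group and let $H_1,\dots,H_m$, with $m\geq0$, be infinite finitely generated subgroups such that
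\begin{equation}
\label{eqn: betti inequality}
	\btwo(G)>\btwo(H_1)+\dots+\btwo(H_m).
\end{equation}
Assume that $G$ is finitely presented relative to $H_1,\dots,H_m$, or that $G$ is of type $\mathrm{FP}_2$ over some field.
Then $G$ admits a non-elementary convergence action on a compact metrizable space for which every $H_i$ is parabolic.
In particular $G$ is acylindrically hyperbolic.
\end{theo}

\paragraph{}
The relative setting and the use of a cone-off come from the work of R.~Coulon, M.~Hull and C.~Kent \cite{CHK}.
They extended to relatively hyperbolic groups the theorem of M.~Kapovich and B.~Kleiner that a finitely presented group is hyperbolic as soon as one of its asymptotic cones is a tree \cite[Appendix]{OOS09}.
They cone off the cosets of the subgroups $H_i$, and the relative finite presentation makes the resulting space simply connected at a bounded scale.
This space is only known to be tree-like in an ultra-limit.
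The Cartan-Hadamard theorem combines the two facts into global hyperbolicity.

We keep the cone-off to handle the subgroups $H_i$, and our argument also involves simple connectivity and a tree-like limit.
However an $\ell^2$-Betti number says nothing a priori about asymptotic cones.
We take a different limit, and simple connectivity enters through a local-to-global principle for cuts.

\paragraph{}
The argument runs as follows.
A dimension count provides a function $\varphi$ of finite energy on the cone-off, with values in $[0,1]$, which equals $0$ and $1$ on two infinite sets.
We can arrange that almost every level cuts the cone-off into exactly two connected parts.
Let us compare $\varphi$ with its translate by an element $g\in G$.
Because the cone-off is simply connected, a level of $\varphi$ and a level of the translate can only cross if they both meet one of the defining loops (Lemma~\ref{res: local to global}).
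Hence the measure of the set of crossing pairs of levels is bounded by a sum, over the defining loops, of products of two oscillations.

Since the energy is finite, this sum is a matrix coefficient of a multiple of the regular representation.
It therefore tends to zero as $g$ goes to infinity.
It follows that the image of $G$ in the square $[0,1]^2$ under the two functions degenerates, in any ultra-limit, to a subset of a cross (Proposition~\ref{res: cross}).
This is exactly the convergence property for the compactification of $G$ defined by the translates of $\varphi$.

\paragraph{}
Several ingredients have classical ancestors.
Harmonic functions are used to produce actions on trees in M.~Gromov's proof of Stallings' theorem \cite{Kap14}.
Lemma~\ref{res: local to global} is a form of the connectedness of minimal cuts in simply connected complexes \cite{Dun85,BB99,Tim07}.
Proposition~\ref{res: area} is a length-area estimate, reminiscent of V.~Guirardel's intersection number \cite{Gui05}, and Proposition~\ref{res: cross} is an inequality of Behrstock type \cite{Beh06,BBF15}.
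Our compactification is a quotient of the one of Royden; related boundaries of hyperbolic groups are studied in \cite{BK15}.

\paragraph{Outline of the paper.}
Section~\ref{sec: generalities} fixes the vocabulary and ends with a geometric form of our result (Theorem~\ref{res: geometric form}).
In Section~\ref{sec: cone-off} we build the cone-off and check that it meets the hypotheses of this statement.
Theorem~\ref{res: geometric form} is proved in Section~\ref{sec: proof}.
In Section~\ref{sec: applications} we deduce the theorems above, draw some consequences and raise a few questions.

\section{Generalities about graphs and group actions.}
\label{sec: generalities}

\paragraph{}
Throughout, $G$ is a countable group.
A sequence of elements of $G$ \emph{diverges} if it eventually leaves every finite subset.
Given a non-principal ultra-filter $\omega$ on $\N$, we write $\limo y_n$ for the $\omega$-limit of a sequence of points in a compact metric space.
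If $(Y_n)$ is a sequence of subsets of this space, $\limo Y_n$ is the set of all $\limo y_n$ with $y_n\in Y_n$.

\subsection{Functions of finite energy}

\begin{defi}
A \emph{$G$-graph} is an oriented graph $X$ with an orientation preserving action of $G$, such that $G$ acts freely on the edges with finitely many orbits.
\end{defi}

Multiple edges and vertices of infinite degree are allowed.
We write $V$ and $E$ for the sets of vertices and edges, and $e^-$, $e^+$ for the initial and terminal vertices of an edge $e$.
Paths may cross edges in either direction, and a \emph{loop} is a finite closed path.
A set of vertices is \emph{connected} if it spans a connected subgraph.
For a function $f$ on $V$ we put $df(e)=f(e^+)-f(e^-)$.
A function $f:V\to\R$ has \emph{finite energy} if $df\in\ell^2(E)$.

\begin{lemm}
\label{res: oscillation}
Let $f$ be a function of finite energy on a connected $G$-graph $X$.
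\begin{enumerate}
	\item For every finite path $P$, the function $m_P(g)=\max_{gP}f-\min_{gP}f$ belongs to $\ell^2(G)$.
	\item For all vertices $v,w$ and every divergent sequence $(g_n)$, we have $f(g_nv)-f(g_nw)\to0$.
\end{enumerate}
\end{lemm}

\begin{proof}
We have $m_P(g)\leq\sum_{e\in P}|df(ge)|$.
Since $G$ acts freely on $E$, each function $g\mapsto df(ge)$ is square summable.
This proves the first point.
For the second one, take for $P$ a path from $v$ to $w$.
\end{proof}

\subsection{The first $\ell^2$-Betti number}
\label{sec: betti}

\paragraph{}
Let $X$ be a $G$-graph.
The space $\ell^2(E)$ is a finite sum of copies of $\ell^2(G)$.
The \emph{dimension} of a closed $G$-invariant subspace $\mathcal H$, with orthogonal projection $\pi$, is
\begin{equation}
\label{eqn: dimension}
	\dim_G\mathcal H=\sum_{e\in E/G}\langle\pi\delta_e,\delta_e\rangle.
\end{equation}
We use real scalars; complexifying does not change this number.
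The dimension is monotone and additive, and $\dim_G\ell^2(G)=1$.
For a bounded equivariant operator $T$ between two such spaces, the dimension of the source is $\dim_G\ker T+\dim_G\overline{\operatorname{im}T}$ \cite[Theorem 1.12]{Luc02}.

\paragraph{}
We denote by $\mathcal Z(X)$ the space of all $df$, where $f$ has finite energy.
It is the orthogonal complement in $\ell^2(E)$ of the loops of $X$, seen as $1$-chains.
Hence it is closed and invariant.

Suppose that $G$ is infinite and generated by a finite set $S$.
Its Cayley graph $\Gamma$, with one edge from $x$ to $xs$ for every $(x,s)\in G\times S$, is a $G$-graph.
The closure of $d(\ell^2(G))$ in $\mathcal Z(\Gamma)$ has dimension $1$, and the quotient is the first reduced $\ell^2$-cohomology of $G$, whose dimension is $\btwo(G)$ \cite{CG86,BV97,PT11}.
Thus
\begin{equation}
\label{eqn: betti}
	\dim_G\mathcal Z(\Gamma)=1+\btwo(G).
\end{equation}
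Virtually cyclic groups, and in particular finite groups, have $\btwo=0$.

\subsection{Convergence actions}

\begin{defi}
An action of $G$ by homeomorphisms on an infinite compact metrizable space $M$ is a \emph{convergence action} if every divergent sequence of $G$ has a subsequence $(g_n)$ for which there are $\xi,\eta\in M$ such that $g_n$ converges to $\eta$ uniformly on the compact subsets of $M\setminus\{\xi\}$.
It is \emph{non-elementary} if $G$ preserves no set consisting of one or two points.
\end{defi}

An equivalent requirement is that $G$ acts properly discontinuously on the space of distinct triples \cite{Bow99}.
The \emph{limit set} of a subgroup $H$ consists of the points $\eta$ that arise from sequences in $H$.
We call $H$ \emph{parabolic} if its limit set is a single point.
In this case $H$ acts properly discontinuously on the complement of that point.
We will use two known results.

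\begin{prop}{\rm \cite[Section 2]{Tuk94}, \cite{Bow99}}
\label{res: non-elementary}
Consider a convergence action of $G$ on $M$ whose limit set $\Lambda$ has at least two points.
If $G$ is not virtually cyclic, then the action is non-elementary.
Moreover, for every open set $U$ meeting $\Lambda$, there is an element $g\in G$ of infinite order such that $g^n(M\setminus U)\subset U$ for all $n\neq0$.
\end{prop}

\begin{theo}[Sun]{\rm \cite{Sun19}}
\label{res: sun}
A group which admits a non-elementary convergence action on a compact metrizable space is acylindrically hyperbolic.
\end{theo}

\subsection{Statement of the main theorem}

\begin{defi}
A connected $G$-graph $X$ is \emph{homologically simply connected} if there exist a field $\kk$ and a finite set $\mathcal L$ of loops whose $G$-translates span $H_1(X;\kk)$.
\end{defi}

The next statement involves no Betti number.
It is the geometric core of Theorem~\ref{res: intro - relative}.

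\begin{theo}
\label{res: geometric form}
Let $X$ be a connected, homologically simply connected $G$-graph.
Assume that $G$ acts freely on some orbit of vertices, which we identify with $G$.
Suppose that there exist
\begin{enumerate}
	\item two connected sets of vertices $A$ and $B$, each containing infinitely many elements of $G$,
	\item a function $f:V\to[0,1]$ of finite energy, equal to $0$ on $A$ and to $1$ on $B$.
\end{enumerate}
Then $G$ admits a convergence action on a compact metrizable space, whose limit set has at least two points, and for which every infinite vertex stabilizer of $X$ is parabolic.
\end{theo}

\section{Cone-off over a Cayley graph.}
\label{sec: cone-off}

\paragraph{}
In this section $G$ and $H_1,\dots,H_m$ are as in Theorem~\ref{res: intro - relative}.
By~(\ref{eqn: betti inequality}) the group $G$ is infinite.

\subsection{Definition and simple connectivity.}

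\paragraph{}
For each $i$ we fix a finite generating set $S_i$ of $H_i$.
We choose a finite set $S_0$ such that the disjoint union $S=S_0\sqcup S_1\sqcup\dots\sqcup S_m$ generates $G$.
If $G$ is relatively finitely presented, we take $S_0$ from such a presentation.
Let $\Gamma$ be the Cayley graph of $G$ for $S$.
For $i\geq1$, let $\Gamma_i$ be the subgraph formed by all the vertices and by the edges labeled in $S_i$.
It consists of one copy of the Cayley graph of $H_i$ for each coset $xH_i$.

\begin{defi}
The \emph{cone-off} $\dot\Gamma$ is obtained from $\Gamma$ by adding, for every $i\in\{1,\dots,m\}$, one vertex for each coset of $H_i$, called its \emph{apex}, and one edge from each $x\in G$ to the apex of $xH_i$.
\end{defi}

It is a connected $G$-graph, and the stabilizer of the apex of $H_i$ is $H_i$.
If $m=0$, then $\dot\Gamma=\Gamma$.
The following is the combinatorial counterpart of the simple connectivity of the cone-off in \cite{CHK}.

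\begin{prop}
\label{res: simply connected}
The cone-off $\dot\Gamma$ is homologically simply connected.
\end{prop}

\begin{proof}
For $i\geq1$ and $s\in S_i$, consider the triangle through $1$, $s$ and the apex of $H_i$.
Let $\kk$ be a field and let $N\subset H_1(\dot\Gamma;\kk)$ be spanned by the translates of these finitely many triangles.
Modulo $N$, a path of $\Gamma_i$ from $x$ to $y$ equals the path of length two from $x$ to $y$ through the apex of $xH_i$.
Hence every loop of $\Gamma_i$ lies in $N$, and every loop of $\dot\Gamma$ is congruent modulo $N$ to a loop of $\Gamma$.

If $G$ is relatively finitely presented, it has a presentation $\langle S\mid R\cup R_1\cup\dots\cup R_m\rangle$, where $R$ is finite and $R_i$ consists of words in $S_i$.
The loops labeled by the relators span $H_1(\Gamma;\kk)$.
So we may take for $\mathcal L$ the triangles together with one loop for each word of $R$.

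If $G$ is of type $\mathrm{FP}_2$ over $\kk$, then $H_1(\Gamma;\kk)$ is a finitely generated $\kk G$-module.
It is spanned by loops, hence generated by finitely many of them.
We add these loops to the triangles.
\end{proof}

\subsection{Harmonic functions on the cone-off.}

\paragraph{}
We begin with a dimension count in the spirit of \cite{PT11}.

\begin{lemm}
\label{res: dimension count}
We have $\dim_G\mathcal Z(\dot\Gamma)>1$.
\end{lemm}

\begin{proof}
The space $\mathcal Z(\Gamma_i)$ is the orthogonal sum, over the cosets of $H_i$, of copies of the corresponding space for the Cayley graph of $H_i$.
By~(\ref{eqn: dimension}) and~(\ref{eqn: betti}), its dimension is $1+\btwo(H_i)$.
Consider the bounded equivariant operator
\begin{equation*}
	T:\mathcal Z(\Gamma)\oplus\ell^2(G)^m\longrightarrow\bigoplus_{i=1}^m\mathcal Z(\Gamma_i),
	\qquad
	T(df,u_1,\dots,u_m)=\Big(d(f+u_i)\big|_{\Gamma_i}\Big)_{1\leq i\leq m}.
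\end{equation*}
We see its source as a subspace of the $\ell^2$-cochains of $\dot\Gamma$, the number $u_i(x)$ being the value on the edge from $x$ to the apex of $xH_i$.
An element lies in $\ker T$ if and only if each $f+u_i$ is constant on every coset of $H_i$.
Assigning these constants to the apices, we find that $\ker T=\mathcal Z(\dot\Gamma)$.
Therefore
\begin{equation*}
	\dim_G\mathcal Z(\dot\Gamma)\geq1+\btwo(G)+m-\sum_{i=1}^m\big(1+\btwo(H_i)\big),
\end{equation*}
and the right-hand side is larger than $1$ by~(\ref{eqn: betti inequality}).
\end{proof}

\begin{prop}
\label{res: separating function}
The cone-off carries sets $A$, $B$ and a function $f$ as in Theorem~\ref{res: geometric form}.
\end{prop}

\begin{proof}
The vertices $x\in G$ all have the same finite degree.
Hence $\delta_x\mapsto d\delta_x$ defines a bounded equivariant operator from $\ell^2(G)$ to $\mathcal Z(\dot\Gamma)$, and the closure of its image has dimension at most $1$.
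By Lemma~\ref{res: dimension count}, there is a non-constant function $h$ of finite energy on $\dot\Gamma$ such that $dh$ is orthogonal to $d\delta_x$ for every $x\in G$.
In other words, the value of $h$ at each $x\in G$ is the average of its values at the other ends of the edges at $x$.

Choose vertices $a,b$ and real numbers $s_0,s_1$ such that $h(a)<s_0<s_1<h(b)$.
Let $A$ be the component of $a$ in $\{h<s_0\}$ and $B$ the component of $b$ in $\{h>s_1\}$.
We claim that $B\cap G$ is infinite.

Suppose first that $B$ contains the apex $c$ of a coset $xH_i$.
This coset is infinite and $\sum_{y\in xH_i}|h(y)-h(c)|^2$ is finite.
So all but finitely many of its elements satisfy $h(y)>s_1$.
Being adjacent to $c$, they lie in $B$.

Suppose now that $B$ is a finite subset of $G$.
Let $x$ be a point where $h$ achieves its maximum on $B$.
No neighbor of $x$ has a larger value.
By the mean value property all the neighbors of $x$ have the same value as $x$, so they lie in $B$ and achieve the maximum too.
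As $\dot\Gamma$ is connected, $B$ contains every vertex.
This is absurd since $a\notin B$, and the claim follows.

In the same way $A\cap G$ is infinite.
We obtain $f$ by truncating $(h-s_0)/(s_1-s_0)$ below at $0$ and above at $1$, which does not increase its energy.
\end{proof}

\section{Proof of Theorem~\ref{res: geometric form}}
\label{sec: proof}

\paragraph{}
Let $X$, $A$, $B$ and $f$ be as in Theorem~\ref{res: geometric form}.
We fix a field $\kk$ and a finite set of loops $\mathcal L$ whose translates span $H_1(X;\kk)$.
We also fix $a\in A\cap G$ and $b\in B\cap G$.
Note that $V$ is countable.

\subsection{A function with connected levels.}

\begin{defi}
A \emph{bond} is a set of vertices $U$ such that $U$ and its complement $U^c$ are both non-empty and connected.
Two bonds $U$ and $W$ \emph{cross} if none of the sets $U\cap W$, $U\cap W^c$, $U^c\cap W$, $U^c\cap W^c$ is empty.
\end{defi}

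\begin{lemm}
\label{res: monotone}
There exists a function $\varphi:V\to[0,1]$ of finite energy, equal to $0$ on $A$ and to $1$ on $B$, such that $\{\varphi>s\}$ is a bond for all but countably many $s\in(0,1)$.
\end{lemm}

\begin{proof}
We modify $f$ twice. For $v\in V$ let
\begin{equation*}
	\psi(v)=\sup_{P:\,b\to v}\ \min_Pf
	\qquad\text{and}\qquad
	\varphi(v)=\inf_{P:\,a\to v}\ \max_P\psi,
\end{equation*}
where $P$ runs over the finite paths with the indicated endpoints.
Then $0\leq\psi\leq f$ and $\psi\leq\varphi\leq1$.
As $A$ and $B$ are connected, both functions equal $0$ on $A$ and $1$ on $B$.

Let $v$ and $w$ be adjacent vertices with $\psi(v)>\psi(w)$.
Extending by one edge the paths that end at $v$, we get $\psi(w)\geq\min\{\psi(v),f(w)\}$.
This forces $\psi(w)\geq f(w)$, whence $\psi(v)-\psi(w)\leq f(v)-f(w)$.
Thus $|d\psi|\leq|df|$ on every edge.
The same argument, applied to $1-\psi$ and the base point $a$, gives $|d\varphi|\leq|d\psi|$.
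So $\varphi$ has finite energy.

Let $s\in(0,1)$ be a value of neither $\psi$ nor $\varphi$.
The set $\{\psi>s\}$ is the component of $b$ in $\{f>s\}$, so it is connected.
Similarly $\{\varphi<s\}$ is the component of $a$ in $\{\psi<s\}$.
Its complement $\{\varphi>s\}$ is the union of $\{\psi>s\}$ and of the other components of $\{\psi<s\}$.
Since $X$ is connected, each of these components is joined by an edge to $\{\psi>s\}$.
Hence $\{\varphi>s\}$ is connected as well.
\end{proof}

We fix such a function $\varphi$ for the rest of the section.

\subsection{From local to global.}

\paragraph{}
The next lemma is the only place where simple connectivity is used.
It says that two bonds which cross must already meet inside a single defining loop.

\begin{lemm}
\label{res: local to global}
Let $U$ and $W$ be two bonds that cross.
Then there exist $x\in G$ and $L\in\mathcal L$ such that neither $\one_U$ nor $\one_W$ is constant on the vertices of $xL$.
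\end{lemm}

\begin{proof}
Assume the contrary.
Consider the $1$-cochain with values in $\kk$ given by
\begin{equation*}
	\alpha(e)=\one_W(e^-)\,d\one_U(e).
\end{equation*}
Let $x\in G$ and $L\in\mathcal L$.
If $\one_U$ is constant on $xL$, then $\alpha$ is zero on each edge of $xL$.
Otherwise $\one_W$ is constant on $xL$, and along this loop $\alpha$ is a constant multiple of $d\one_U$.
In both cases $\alpha$ evaluates to zero on $xL$.
These loops span $H_1(X;\kk)$, hence $\alpha=dh$ for some function $h:V\to\kk$.

The cochain $\alpha$ vanishes on the edges with both ends in $U$, and on those with both ends in $U^c$.
As these sets are connected, $h$ takes a single value $h_1$ on $U$ and a single value $h_0$ on $U^c$.
The set $W$ is connected and meets both $U$ and $U^c$.
So some edge with both ends in $W$ joins $U^c$ to $U$, and evaluating $\alpha$ on it gives $h_1-h_0=1$.
Likewise some edge with both ends in $W^c$ joins $U^c$ to $U$, which gives $h_1-h_0=0$.
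This is a contradiction.
\end{proof}

For $L\in\mathcal L$ and $x\in G$, let $m_L(x)=\max_{xL}\varphi-\min_{xL}\varphi$.
For $g\in G$ we put
\begin{equation*}
	I(g)=\sum_{L\in\mathcal L}\ \sum_{x\in G}m_L(x)\,m_L(g^{-1}x),
\end{equation*}
and we define a map $\Phi_g:G\to[0,1]^2$ by
\begin{equation*}
	\Phi_g(x)=\big(\varphi(x),\varphi(g^{-1}x)\big).
\end{equation*}
By Lemma~\ref{res: oscillation}, each $m_L$ lies in $\ell^2(G)$.
Approximating it by finitely supported functions and using the Cauchy-Schwarz inequality, we see that
\begin{equation}
\label{eqn: mixing}
	I(g_n)\longrightarrow0\quad\text{for every divergent sequence }(g_n).
\end{equation}

\begin{prop}
\label{res: area}
Let $g\in G$ and let $J,J'\subset(0,1)$ be compact intervals.
If $\Phi_g(G)$ meets each of the four components of $([0,1]\setminus J)\times([0,1]\setminus J')$, then $|J|\,|J'|\leq I(g)$.
\end{prop}

\begin{proof}
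By Lemma~\ref{res: monotone}, for almost every $(s,t)\in J\times J'$ the sets $U=\{\varphi>s\}$ and $W=g\{\varphi>t\}$ are bonds.
They cross by assumption.
According to Lemma~\ref{res: local to global}, there are $x\in G$ and $L\in\mathcal L$ such that $(s,t)$ lies in the rectangle
\begin{equation*}
	\Big[\min_{xL}\varphi,\ \max_{xL}\varphi\Big]\times\Big[\min_{g^{-1}xL}\varphi,\ \max_{g^{-1}xL}\varphi\Big].
\end{equation*}
Thus these countably many rectangles cover $J\times J'$ up to a null set.
The sum of their areas is $I(g)$.
\end{proof}

\subsection{Passing to an ultra-limit.}

\paragraph{}
We now show that two distant translates of $\varphi$ map the group into a tree, up to an error that disappears in the limit.

\begin{prop}
\label{res: cross}
Let $(g_n)$ be a divergent sequence of $G$ and $\omega$ a non-principal ultra-filter.
Put $p=\limo\varphi(g_n)$ and $q=\limo\varphi(g_n^{-1})$.
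Then
\begin{equation*}
	\limo\Phi_{g_n}(G)\subset\big(\{p\}\times[0,1]\big)\cup\big([0,1]\times\{q\}\big).
\end{equation*}
\end{prop}

\begin{proof}
Suppose that there is a sequence $(x_n)$ in $G$ such that $\limo\Phi_{g_n}(x_n)=(u,v)$ with $u\neq p$ and $v\neq q$.
Choose compact intervals of positive length, $J$ strictly between $p$ and $u$, and $J'$ strictly between $q$ and $v$.
Let $z\in\{a,b\}$ be such that $\varphi(z)$ and $v$ lie on the same side of $J'$.
The sequences $(g_n)$ and $(g_n^{-1})$ both diverge, so Lemma~\ref{res: oscillation} gives
\begin{equation*}
	\limo\Phi_{g_n}(a)=(0,q),\qquad
	\limo\Phi_{g_n}(b)=(1,q),\qquad
	\limo\Phi_{g_n}(g_nz)=(p,\varphi(z)).
\end{equation*}
Consider the four components of $([0,1]\setminus J)\times([0,1]\setminus J')$.
The points $(0,q)$ and $(1,q)$ lie in the two components located on the side of $q$.
The points $(p,\varphi(z))$ and $(u,v)$ lie in the other two.
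These components are open in $[0,1]^2$, hence $\Phi_{g_n}(G)$ meets all four of them for $\omega$-almost every $n$.
By Proposition~\ref{res: area}, we have $I(g_n)\geq|J|\,|J'|>0$ for infinitely many $n$.
This contradicts~(\ref{eqn: mixing}).
\end{proof}

\subsection{Group action on the compactification.}

\paragraph{}
Let $K=[0,1]\times\{0,1\}$.
We embed $G$ in the compact metrizable space $K^G$ by
\begin{equation*}
	x\longmapsto\big(\varphi(hx),\,\one_{\{1\}}(hx)\big)_{h\in G}.
\end{equation*}
Let $\bar G$ be the closure of the image, and $\partial G=\bar G\setminus G$.
The formula $(g\zeta)_h=\zeta_{hg}$ defines an action of $G$ on $\bar G$ by homeomorphisms, which extends the left multiplication.
The restriction of $\varphi$ to $G$ extends to a continuous function on $\bar G$, still denoted by $\varphi$.
We record three properties.
\begin{enumerate}
	\item[(C1)] The points of $G$ are isolated in $\bar G$.
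	\item[(C2)] If $\zeta,\zeta'\in\partial G$ are distinct, then $\varphi(h\zeta)\neq\varphi(h\zeta')$ for some $h\in G$.
	\item[(C3)] If a sequence $(y_n)$ of $G$ converges to $\zeta\in\partial G$, then so does $(y_nz)$ for every $z\in G$.
\end{enumerate}
Indeed, the clopen set of points whose coordinate of index $x^{-1}$ lies in $[0,1]\times\{1\}$ meets $G$, hence $\bar G$, only at $x$.
This proves (C1).
It also shows that every coordinate of a point of $\partial G$ lies in $[0,1]\times\{0\}$, whence (C2).
Finally (C3) follows from Lemma~\ref{res: oscillation}, applied to the divergent sequences $(hy_n)$ for $h\in G$.

\begin{prop}
\label{res: convergence}
Let $(g_n)$ be a divergent sequence such that $g_n\to\eta$ and $g_n^{-1}\to\xi$ in $\bar G$.
Then $g_n$ converges to $\eta$ uniformly on the compact subsets of $\bar G\setminus\{\xi\}$.
\end{prop}

\begin{proof}
By (C1), $\xi$ and $\eta$ belong to $\partial G$.
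Assume that the conclusion fails.
After passing to a subsequence, there are points $x_n\in\bar G$ such that
\begin{equation*}
	x_n\longrightarrow\xi'\neq\xi\qquad\text{and}\qquad g_nx_n\longrightarrow\eta'\neq\eta.
\end{equation*}
Since $G$ is dense and each $g_n$ is continuous, we may take $x_n\in G$.

If $\xi'\in G$, then $x_n=\xi'$ for large $n$, and $g_nx_n\to\eta$ by (C3), which is excluded.
If $\eta'\in G$, then $x_n=g_n^{-1}\eta'$ for large $n$, and $x_n\to\xi$ by (C3), which is excluded too.
Thus $\xi',\eta'\in\partial G$.
By (C2) there are $h,k\in G$ such that
\begin{equation}
\label{eqn: separation}
	\varphi(k\xi')\neq\varphi(k\xi)\qquad\text{and}\qquad\varphi(h\eta')\neq\varphi(h\eta).
\end{equation}
The sequence $\gamma_n=kg_n^{-1}h^{-1}$ diverges.
By (C3), $\varphi(\gamma_n)$ converges to $\varphi(k\xi)$, and $\varphi(\gamma_n^{-1})$ converges to $\varphi(h\eta)$.
On the other hand
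\begin{equation*}
	\Phi_{\gamma_n}(kx_n)=\big(\varphi(kx_n),\varphi(hg_nx_n)\big)\longrightarrow\big(\varphi(k\xi'),\varphi(h\eta')\big).
\end{equation*}
In view of~(\ref{eqn: separation}), this contradicts Proposition~\ref{res: cross} for the sequence $(\gamma_n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{res: geometric form}]
Since $\bar G$ is compact and metrizable, every divergent sequence has a subsequence to which Proposition~\ref{res: convergence} applies.
So the action of $G$ on $\bar G$ is a convergence action.
The same proposition shows that the limit set of a subgroup is its set of accumulation points in $\partial G$.

The infinite sets $A\cap G$ and $B\cap G$ accumulate at points of $\partial G$ where $\varphi$ equals $0$ and $1$ respectively.
Hence the limit set of $G$ has at least two points.

Let $H$ be the stabilizer of a vertex $v$ of $X$, and assume that it is infinite.
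Let $(y_n)$ be a sequence of $H$ converging to $\zeta\in\partial G$.
For every $h\in G$, Lemma~\ref{res: oscillation} gives
\begin{equation*}
	\varphi(hy_n)-\varphi(hv)=\varphi(hy_n)-\varphi(hy_nv)\longrightarrow0.
\end{equation*}
Thus $\varphi(h\zeta)=\varphi(hv)$ for all $h\in G$.
By (C2) this determines $\zeta$, so $H$ is parabolic.
\end{proof}

\section{Applications and comments}
\label{sec: applications}

\paragraph{}
We first collect the previous results.

\begin{proof}[Proof of Theorems~\ref{res: intro - relative} and~\ref{res: intro - main}]
By Propositions~\ref{res: simply connected} and~\ref{res: separating function}, the cone-off $\dot\Gamma$ satisfies the hypotheses of Theorem~\ref{res: geometric form}.
We get a convergence action of $G$ with at least two limit points.
Each $H_i$ is the stabilizer of an apex, so it is parabolic.
Since $\btwo(G)>0$, the group $G$ is not virtually cyclic.
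The action is therefore non-elementary by Proposition~\ref{res: non-elementary}, and $G$ is acylindrically hyperbolic by Theorem~\ref{res: sun}.
Theorem~\ref{res: intro - main} is the case $m=0$.
\end{proof}

An acylindrically hyperbolic group contains a non-abelian free subgroup and is SQ-universal \cite{DGO17,Osi16}.
Its space of homogeneous quasi-morphisms has infinite dimension \cite{BF02,Osi16}.
If it is finitely generated, then all its asymptotic cones have cut points \cite{Sis16}.
This yields the following vanishing statement.

\begin{coro}
\label{res: consequences}
Let $G$ be a finitely presented group, or more generally a group of type $\mathrm{FP}_2$ over some field.
Then $\btwo(G)=0$ in each of the following cases.
\begin{enumerate}
	\item $G$ has no non-abelian free subgroup, for instance $G$ is a torsion group.
	\item $G$ is not SQ-universal, for instance $G$ is simple.
	\item The space of homogeneous quasi-morphisms of $G$ has finite dimension.
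	\item Some asymptotic cone of $G$ has no cut point.
\end{enumerate}
\end{coro}

The next corollary extends the case of groups of deficiency at least two.
It makes no assumption on the finite quotients of $G$.

\begin{coro}
Let $G=\langle x_1,\dots,x_r\mid w_1^{n_1},\dots,w_k^{n_k}\rangle$, where each $w_j$ has order exactly $n_j$ in $G$.
If $1/n_1+\dots+1/n_k<r-1$, then $G$ is acylindrically hyperbolic.
\end{coro}

\begin{proof}
It suffices to know that $\btwo(G)>0$, which is due to Peterson and Thom \cite{PT11}. We recall the argument.
Let $\Gamma$ be the Cayley graph of this presentation.
The loop labeled by $w_j^{n_j}$ is invariant, as a chain, under a subgroup of order $n_j$.
So its translates span a subspace of dimension at most $1/n_j$.
Hence $\dim_G\mathcal Z(\Gamma)\geq r-\sum_j1/n_j>1$.
If $G$ were finite, $\mathcal Z(\Gamma)$ would be an image of $\ell^2(G)$, of dimension at most $1$.
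Thus $G$ is infinite, and $\btwo(G)>0$ by~(\ref{eqn: betti}).
\end{proof}

The relative statement also has a consequence for finitely presented groups, in the form of a Freiheitssatz.

\begin{coro}
Let $G$ be a finitely presented group and $H$ a non-trivial, torsion-free, finitely generated subgroup with $\btwo(H)<\btwo(G)$.
Then there is an element $g\in G$ of infinite order such that $\langle H,g\rangle=H*\langle g\rangle$.
\end{coro}

\begin{proof}
Theorem~\ref{res: intro - relative} provides a non-elementary convergence action of $G$ on a space $M$, for which the limit set of $H$ is a single point $\xi$.
The action of $H$ on $M\setminus\{\xi\}$ is properly discontinuous, hence free.
So a limit point of $G$ other than $\xi$ has an open neighborhood $U$ such that $hU\subset M\setminus U$ for every $h\in H\setminus\{1\}$.
By Proposition~\ref{res: non-elementary}, some element $g$ of infinite order satisfies $g^n(M\setminus U)\subset U$ for all $n\neq0$.
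The ping-pong lemma concludes the proof.
\end{proof}

\paragraph{The finiteness assumption.}
Finite generation is not enough in Theorem~\ref{res: intro - main}, because of the torsion groups of \cite{Osi09} and the simple groups of \cite{OT13}.
Corollary~\ref{res: consequences} shows that these groups are not of type $\mathrm{FP}_2$ over any field.
Every group is finitely presented relative to itself, so the same examples show that the inequality~(\ref{eqn: betti inequality}) has to be strict.

\paragraph{The exponent two.}
We compared two functions, and the product of two square summable sequences is summable.
If the increments of $\varphi$ are only known to lie in $\ell^p$ for some $p>2$, then the series $I(g)$ may diverge and the proof gives nothing.
We do not know whether a finitely presented group with non-zero reduced $\ell^p$-cohomology in degree one, for some $p\in(2,\infty)$, has to be acylindrically hyperbolic.

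\paragraph{Relative hyperbolicity.}
The cone-off built in \cite{CHK} leads to a relatively hyperbolic structure, that is, to a geometrically finite convergence action.
We make no such claim for the action on $\bar G$.
This suggests two questions about a finitely presented group $G$ with $\btwo(G)>0$.
\begin{itemize}
	\item Is $G$ hyperbolic relative to a finite collection of proper subgroups?
	\item Does $G$ at least have a non-trivial Floyd boundary?
\end{itemize}

\end{document}
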